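\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}
\newtheorem*{eg}{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\hd}{head}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\add}{add}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\SL}{\mathrm{SL}}
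\newcommand{\St}{\mathrm{St}}

\begin{document}
\title[Direct summands and the Casimir operator]{Decomposition of Tensor Products of Irreducible Representations at a Root of Unity:\\ the Casimir Operator Detects Direct Summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ and $L'$ be simple modules for a quantum group of any finite type at a complex root of unity. We prove that a submodule of $L\otimes L'$ is a direct summand if and only if it has a vector space complement stable under the quantum Casimir operator. The Jordan blocks of this operator also give every summand a canonical symmetric filtration with semisimple layers, and determine its Loewy length. We obtain a criterion for rigidity, which shows that every summand with simple socle is rigid. By reduction modulo $p$, tensor products of two restricted simple modules for any simple algebraic group in large characteristic have symmetric filtrations with semisimple layers.
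\end{abstract}

\maketitle

\section*{Introduction}\noindent
For a simple algebraic group in characteristic $p$, or a quantum group at a root of unity, a tensor product $L\otimes L'$ of simple modules is seldom semisimple. One wants to know how it splits and what its indecomposable summands look like. Doty and Henke \cite{DH} settled this for $\SL_2$. Bowman, Doty and Martin \cite{BDM1,BDM2} treated restricted weights for $\SL_3$. For $p\ge5$ they found, module by module, that every summand is rigid and has a symmetric Loewy diagram. They also met summands that are neither simple nor tilting, and they left open the problem of finding all splittings in general.

For other root systems the known results concern special summands or special products. Gruber \cite{Gr2} constructs one distinguished `generic' summand. Completely reducible and multiplicity-free products are studied in \cite{Gr1,Ma}. Among tilting modules for quantum groups, Andersen and Kaneda \cite{AK} proved that the regular projective ones are rigid and found non-rigid ones in type $B_2$, and Hazi \cite{Ha} constructed symmetric semisimple filtrations. We know of no result on the structure of all summands of $L\otimes L'$ in general type.

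This paper gives such results for quantum groups over $\C$, with no condition on the root system or the highest weights. The Casimir operator is the classical tool for proving complete reducibility. We show that on $L\otimes L'$, where complete reducibility fails, it is the only obstruction: a submodule splits off as soon as it splits off for this one operator. The same operator governs the Loewy structure of every summand. These are Theorems \ref{thm:A} and \ref{thm:B} in Section \ref{sec:main}. Theorem \ref{thm:C} draws consequences for algebraic groups. We do not obtain a list of the summands. In characteristic $p$ we prove only Theorem \ref{thm:C}, and not the analogues of Theorems \ref{thm:A} and \ref{thm:B}.

The proofs rest on the description of tensor products by nearby cycles, due to Bezrukavnikov, Finkelberg and Schechtman \cite{BFS}, and on Saito's theory of Hodge modules \cite{Sa1,Sa2}. The idea of identifying an algebraic filtration with a weight filtration on nearby cycles comes from the proof of the Jantzen conjectures by Beilinson and Bernstein \cite{BB}. Related uses of Hodge theory for tensor categories appear in \cite{FH,Go}. Semisimplicity of the layers follows quickly from these inputs. The splitting theorem needs a further idea, because a submodule need not be a Hodge submodule and the polarisation is indefinite. We use projective modules to make a Weil operator act on the set of all submodules.

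\section{Preliminaries}\label{sec:prelim}\noindent
Let $\mathfrak g$ be a simple complex Lie algebra with weight lattice $X$, root lattice $Q$, simple roots $\alpha_i$ and Coxeter number $h$. Write $Q^+$ for the monoid generated by the $\alpha_i$, and $\rho$ for the sum of the fundamental weights. Throughout, $\ell>h$ is an integer prime to $6$ and to $|X/Q|$, and $\zeta\in\C$ is a primitive $\ell$th root of unity.

\subsection{}
Let $U$ be Lusztig's quantum group of $\mathfrak g$ at $\zeta$, with divided powers; see \cite{Lu} and \cite[II.H]{Ja}. All modules are finite dimensional and of type $1$. The simple module of highest weight $\lambda$ is $L(\lambda)$. A module is \emph{rigid} if its radical and socle series coincide.

The $U$-modules form a ribbon category. Its twist $\theta$, the \emph{Casimir operator}, is an automorphism of the identity functor. It is compatible with duals, and it acts by a scalar on each simple module. On a tensor product of two simple modules it is a scalar multiple of the square $R_{21}R$ of the braiding.

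Let $N$ be the logarithm of the unipotent part of $\theta$. It is a nilpotent endomorphism of each module, and it commutes with all homomorphisms. For $M\ne0$, let $d(M)$ be the largest $d$ with $N^dM\ne0$.

\subsection{}\label{ss:W}
By \cite[1.6]{De2}, $M$ has a unique finite increasing filtration $W_jM$ such that $NW_j\subset W_{j-2}$ and
\[
 N^j\colon \gr_jM\longrightarrow\gr_{-j}M\quad\text{is bijective for all }j\ge0,
\]
where $\gr_jM=W_jM/W_{j-1}M$. A Jordan block of size $n+1$ contributes one dimension to each of $\gr_n,\gr_{n-2},\dots,\gr_{-n}$. The $W_j$ are sums of intersections of kernels and images of powers of $N$. So they are submodules, and homomorphisms preserve them. The construction commutes with direct sums, duality and exact functors. If $d=d(M)$, then
\[
 W_d=M,\qquad W_{d-1}=\ker N^d,\qquad W_{-d}=N^dM,\qquad W_{-d-1}=0.
\]

For a submodule $Y\subset M$, let $\gr_j^MY$ be the image of $Y\cap W_jM$ in $\gr_jM$, and put
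\[
 \deg_MY=\sum_j j\,\dim\gr^M_jY .
\]
For $j>0$ the map $N^j\colon\gr^M_jY\to\gr^M_{-j}Y$ is injective. Hence $\deg_MY\le0$, with equality exactly when all these maps are bijective. Equality holds if $Y$ has a $\theta$-stable vector space complement, since then $Y\cap W_jM=W_jY$.

\subsection{}\label{ss:C}
Let $u\subset U$ be the small quantum group, and $\cC$ the category of finite dimensional $u$-modules with a compatible $X$-grading. This is again a ribbon category, and restriction from $U$ preserves tensor products and $\theta$. So \ref{ss:W} applies in $\cC$.

The simple objects $\hL(\nu)$ of $\cC$ are labelled by their highest weights $\nu\in X$, and they have no self-extensions. The Steinberg module $\St=\hL((\ell-1)\rho)$ is projective, and hence so is every $\St\otimes\hL(\mu)$. Each $\hL(\nu)$ is a quotient of such a product: take $\hL(\mu)^*$ to be a simple quotient of $\St\otimes\hL(\nu)^*$.

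\begin{lem}\label{lem:small}
Let $M$ be a $U$-module.
\begin{enumerate}[label={\rm(\alph*)},leftmargin=*]
\item The socle and radical series of $M$ over $U$ agree with those in $\cC$.
\item A $U$-submodule which is a direct summand in $\cC$ is a direct summand over $U$.
\item $\rad\End_U(M)=\End_U(M)\cap\rad\End_\cC(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G_\C$ be the simply connected group of $\mathfrak g$, with maximal torus $T_\C$. By the quantum Frobenius map, $G_\C$ acts on every space $\Hom_u(M,M')$, compatibly with composition. The $G_\C$-invariants are $\Hom_U(M,M')$ and the $T_\C$-invariants are $\Hom_\cC(M,M')$.

The socle of $M$ in $\cC$ is $\bigoplus L(\nu)\otimes\Hom_u(L(\nu),M)$, summed over restricted $\nu$. By Lusztig's tensor product theorem this is a semisimple $U$-submodule. Conversely, simple $U$-modules are semisimple in $\cC$. So the two socles agree, and induction and duality give (a).

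In (b), the restriction map $\Hom_u(M,Y)\to\End_u(Y)$ is onto, and it stays onto on $G_\C$-invariants.

For (c), put $E=\End_u(M)$, and let $H$ be $G_\C$ or $T_\C$. Then $E^H$ maps onto $(E/\rad E)^H$. This algebra is semisimple, being a product of endomorphism algebras of completely reducible projective representations of $H$. Thus $\rad(E^H)=E^H\cap\rad E$ in both cases.
\end{proof}

\section{Main Results}\label{sec:main}\noindent
Let $\F$ be the family of indecomposable direct summands of the modules $L(\lambda)\otimes L(\mu)$, where $\lambda$ and $\mu$ are arbitrary dominant weights. Let $\add\F$ be the class of finite direct sums of members of $\F$. The first theorem determines all splittings.

\begin{thm}\label{thm:A}
Let $M\in\add\F$; for instance, let $M$ be a tensor product of two simple $U$-modules.
\begin{enumerate}[label={\rm(\alph*)},leftmargin=*,itemsep=0.4em]
\item For a submodule $Y\subset M$ the following are equivalent:
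\begin{enumerate}[label={\rm(\roman*)}]
\item $Y$ is a direct summand of $M$;
\item $Y$ has a vector space complement stable under $\theta$;
\item $\deg_MY=0$.
\end{enumerate}
\item An endomorphism of $M$ lies in $\rad\End_U(M)$ if and only if it induces zero on every $\gr_jM$. The multiplicity of any $Y\in\F$ as a direct summand of $M$ is
\[
 \dim\Hom_U(Y,M)-\dim\Hom_U(Y,W_{d(Y)-1}M).
\]
\end{enumerate}
\end{thm}

The second theorem describes the structure of the summands.

\begin{thm}\label{thm:B}
Let $0\ne M\in\add\F$ and $d=d(M)$.
\begin{enumerate}[label={\rm(\alph*)},leftmargin=*,itemsep=0.4em]
\item Every layer $\gr_jM$ is semisimple.
\item The Loewy length of $M$ is $2d+1$. In particular, $M$ is semisimple if and only if $\theta$ is diagonalisable on $M$.
\item The head and the socle of $M$ are isomorphic.
\item $M$ is rigid if and only if $\soc M=N^dM$, and then $W_\bullet M$ is its Loewy series. In particular, every member of $\F$ with simple socle is rigid.
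\end{enumerate}
\end{thm}

\begin{rmks}
1. By Theorem \ref{thm:A}(a), a simple submodule of $L\otimes L'$ is a direct summand exactly when it is not contained in the image of $N$. A summand is indecomposable exactly when all its non-zero proper submodules have negative degree.

2. The characters of the layers are read off from the Jordan types of $R_{21}R$ on the weight spaces. Since $\gr_j\cong\gr_{-j}$, the Loewy diagram of a rigid summand is symmetric.

3. Nothing similar holds for general modules. On a reducible Weyl module $\theta$ is a scalar, yet no non-zero proper submodule splits off.
\end{rmks}

Now suppose that $\ell=p$ is prime. Let $G$ be the simply connected group with the same root system over an algebraically closed field $k$ of characteristic $p$. Write $\overline L(\nu)$ for its simple modules. For dominant $\lambda,\mu$ consider the condition
\begin{equation}\label{eq:L}
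 \ch\overline L(\nu)=\ch L(\nu)\quad\text{for $\nu=\lambda$, for $\nu=\mu$, and for all dominant }\nu\le\lambda+\mu.\tag{L}
\end{equation}

\begin{thm}\label{thm:C}
If $p$ exceeds a bound depending only on the root system, then \eqref{eq:L} holds for all restricted $\lambda,\mu$. For $\SL_3$ it suffices that $p\ge5$.

Assume \eqref{eq:L}, and put $M=L(\lambda)\otimes L(\mu)$. Then the $G$-module $\overline M=\overline L(\lambda)\otimes\overline L(\mu)$ has a filtration with semisimple layers $\overline M_j$ such that
\[
 [\overline M_j:\overline L(\nu)]=[\gr_jM:L(\nu)]\quad\text{for all }j,\nu .
\]
For $j\ge0$ we have $\overline M_j\cong\overline M_{-j}$, and $\overline M_{j+2}$ is isomorphic to a summand of $\overline M_j$. The Loewy length of $\overline M$ is at most $2d(M)+1$. In particular, $\overline M$ is completely reducible if $R_{21}R$ is diagonalisable on $M$.
\end{thm}

Section \ref{sec:sheaves} sets up the geometry. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are then proved in Sections \ref{sec:split}, \ref{sec:loewy} and \ref{sec:modp} respectively.

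\section{Tensor products and Hodge modules}\label{sec:sheaves}\noindent
Here we state the results that we quote and combine them in the form needed later.

\subsection{}
For $\alpha=\sum a_i\alpha_i\in Q^+$, let $\A^\alpha=\prod_i\operatorname{Sym}^{a_i}\C$ be the affine space of coloured effective divisors of degree $\alpha$. Its \emph{open stratum} consists of the divisors whose points are all distinct and non-zero.

Fix $\eta\in X$, and let $\cC_\eta\subset\cC$ consist of the modules whose weights are all $\le\eta$. The category $\cC$ is a direct sum over the cosets in $X/Q$, and finitely many objects in one coset lie in a common $\cC_\eta$.

For $0\le\eta-\nu\le\alpha$, let $S_\nu\subset\A^\alpha$ be the set of divisors containing the origin with multiplicity at least $\eta-\nu$. Then $S_\nu\cong\A^{\alpha-\eta+\nu}$, and we write $S_\nu^\circ$ for its open stratum. Note that $S_{\nu'}\subset S_\nu$ if and only if $\nu'\le\nu$.

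The main theorem of \cite{BFS} (see Parts 0 and III there) is an equivalence of braided tensor categories between $\cC$ and the category of finite factorizable sheaves. We use the following part of it.

\begin{prop}[\cite{BFS}]\label{prop:BFS}
For each $\alpha\in Q^+$ there is an exact linear functor $M\mapsto M^\alpha$ from $\cC_\eta$ to complex perverse sheaves on $\A^\alpha$, with the following properties.
\begin{enumerate}[label={\rm(F\arabic*)},leftmargin=*,itemsep=0.3em]
\item If $0\le\eta-\nu\le\alpha$, then $\cL_\nu=\hL(\nu)^\alpha$ is the intermediate extension of a rank one local system of finite order on $S_\nu^\circ$.
\item Given $M$ and $M'$, the map $\Hom_\cC(M,M')\to\Hom(M^\alpha,M'^\alpha)$ is bijective for all large $\alpha$.
\item Let $\nu=\lambda+\mu$ and $0\le\eta-\nu\le\alpha$. There is a rank one local system of finite order on
\[
 \{(z,D)\in\C\times S_\nu^\circ: z\ne0,\ z\notin D\}
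\]
whose intermediate extension $\mathcal G$ to $\C\times\A^\alpha$ has nearby cycles
\[
 \psi_z\mathcal G\cong(\hL(\lambda)\otimes\hL(\mu))^\alpha .
\]
The monodromy corresponds to a scalar multiple of $\theta^{\pm1}$.
\end{enumerate}
\end{prop}

Property (F2) expresses the stabilisation of morphisms of finite factorizable sheaves. As for (F3), the tensor product in \cite{BFS} is defined by gluing two sheaves placed at $0$ and $z$ and taking nearby cycles as $z\to0$. For simple objects the glued sheaf is locally an external product of intermediate extensions, so it is itself an intermediate extension. The sign in $\theta^{\pm1}$ depends on conventions and will not matter.

\subsection{}\label{ss:hodge}
By a \emph{Hodge module} we mean a real mixed Hodge module \cite{Sa1,Sa2} together with an endomorphism $J$ satisfying $J^2=-1$. Its underlying perverse sheaf is then complex. Polarisations are required to be $J$-invariant.

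A unitary complex local system underlies a polarised real variation of any prescribed weight $n$: give it type $(n,0)$ and give its conjugate type $(0,n)$. So we may regard each $\cL_\nu$ as a polarised Hodge module of weight $0$, and each $\mathcal G$ as one of weight $1$.

Let $\mathcal X^\vee$ denote the Verdier dual of $\mathcal X$ with the conjugate complex structure. The polarisation identifies $\cL_\nu^\vee$ with $\cL_\nu$. We use three facts from Saito's theory.

\begin{enumerate}[label={\rm(H\arabic*)},leftmargin=*,itemsep=0.3em]
\item The $\Hom$ and $\Ext$ spaces between the perverse sheaves underlying Hodge modules carry functorial mixed Hodge structures. Composition, evaluation and connecting maps are morphisms. For pure modules of weights $w$ and $w'$, the $\Hom$ space from the first to the second is pure of weight $w'-w$.
\item The perverse sheaf underlying a polarisable pure Hodge module is semisimple. On a dense open part of each strict support, a polarisation gives, up to sign, a polarised variation of Hodge structure.
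\item Let $\mathcal G$ be polarised of weight $1$, and let $N$ be the logarithm of the unipotent part of the monodromy on $\cM=\psi_z\mathcal G$. Then $\cM$ is a Hodge module, its weight filtration is the filtration of \ref{ss:W}, and $N$ has type $(-1,-1)$. The polarisation induces an isomorphism $\cM\cong\cM^\vee$ for which $N$ is skew. For $j\ge0$, the induced pairing composed with $N^j$ polarises the primitive part $\ker(N^{j+1})\subset\gr_j\cM$. See \cite[5.1, 5.2]{Sa1}.
\end{enumerate}

Identify a space $V$ in (H1) with the $\sqrt{-1}$-eigenspace of $J$ in $V\otimes_{\mathbb R}\C$. It then inherits Deligne's bigrading $V=\bigoplus V^{a,b}$ \cite[1.2]{De1}, which splits the weight filtration and respects morphisms and tensor products. Define the \emph{Weil operator} $C$ to be $(-1)^b$ on $V^{a,b}$. Then
\begin{equation}\label{eq:Cmult}
 C(fg)=C(f)\,C(g)
\end{equation}
for all composable homomorphisms $f,g$ of the underlying perverse sheaves.

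\subsection{}\label{ss:setup}
Call $M\in\cC_\eta$ a \emph{product sum} if it is a finite direct sum of modules $\hL(\lambda)\otimes\hL(\mu)$. The restriction to $\cC$ of any $L(\lambda)\otimes L(\mu)$ is a product sum, for suitable $\eta$.

In each argument below we take $\alpha$ large enough that (F1)--(F3) apply to the finitely many modules named. These always include $M$, the $W_jM$, the $\gr_jM$ and their composition factors. We identify their $\Hom$ spaces with those of the corresponding sheaves. Put
\[
 \cM=M^\alpha,\qquad \cW_j=(W_jM)^\alpha,\qquad H^\nu_j=\Hom_\cC(\hL(\nu),\gr_jM).
\]
For $j\ge0$, let $P^\nu_j$ be the kernel of $N^{j+1}$ on $H^\nu_j$.

\begin{prop}\label{prop:HR}
Let $M$ be a product sum.
\begin{enumerate}[label={\rm(\alph*)},leftmargin=*,itemsep=0.3em]
\item $\cM$ is a Hodge module with weight filtration $\cW_\bullet$. Each $\gr_jM$ is semisimple in $\cC$, and $H^\nu_j$ is pure of weight $j$.
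\item There is an isomorphism $\cM\cong\cM^\vee$ for which $\cW_j^\perp=\cW_{-j-1}$. It induces perfect sesquilinear pairings $\langle\ ,\ \rangle\colon H^\nu_j\times H^\nu_{-j}\to\C$. The operator $N$ is skew for these pairings and anticommutes with $C$.
\item For $j\ge0$, a non-zero multiple of $\langle x,N^jCy\rangle$ is a positive definite Hermitian form on $P^\nu_j$.
\end{enumerate}
\end{prop}

\begin{proof}
By (F3), $\cM$ is the nearby cycle sheaf of a polarised Hodge module of weight $1$, namely a direct sum of modules $\mathcal G$. The two operators called $N$ agree up to sign. As the functor is exact, (H3) shows that $\cW_\bullet$ is the weight filtration.

By (H2), $(\gr_jM)^\alpha$ is semisimple. The $\cL_\nu$ are simple and pairwise non-isomorphic, so (F2) gives $\dim H^\nu_j=[\gr_jM:\hL(\nu)]$. Thus $\gr_jM$ is semisimple, and evaluation is an isomorphism of Hodge modules
\[
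 \textstyle\bigoplus_\nu H^\nu_j\otimes\cL_\nu\cong\gr_j\cM .
\]
This proves (a). Part (b) follows from (H3) and $\cL_\nu\cong\cL_\nu^\vee$.

For (c), take the fibre of the primitive part $P^\nu_j\otimes\cL_\nu$ at a general point of $S_\nu$. It is a polarised Hodge structure, and the fibre of $\cL_\nu$ is one dimensional. So, up to a constant, $\langle x,N^jy\rangle$ is a Hermitian form on $P^\nu_j$ for which the Hodge decomposition is orthogonal and which is definite of sign $(-1)^b$ on the part of type $(a,b)$.
\end{proof}

\section{Direct summands}\label{sec:split}\noindent
Throughout this section $M$ is a product sum. For a submodule $Y\subset M$, put
\[
 H^\nu_j(Y)=\Hom_\cC(\hL(\nu),\gr^M_jY)\subset H^\nu_j .
\]

\subsection{}
Choose a projective product sum $P$ having every composition factor of $M$ as a quotient. This is possible by \ref{ss:C}, after enlarging $\eta$. Include $P$ among the modules named in \ref{ss:setup}. Then $C$ acts on $\End(P)$ and on $\Hom(P,M)$.

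\begin{lem}\label{lem:twist}
For each submodule $Y\subset M$ there is a submodule $Y^C\subset M$ such that
\[
 H^\nu_j(Y^C)=C\,H^\nu_j(Y)\quad\text{for all }j,\nu .
\]
If $Y$ is a direct summand of $M$, then $Y^C\cong Y$.
\end{lem}

\begin{proof}
By \eqref{eq:Cmult}, $V=C\Hom(P,Y)$ is a right $\End(P)$-submodule of $\Hom(P,M)$. Let $Y^C$ be the sum of the images of the elements of $V$. Since $P$ is projective, every map $P\to Y^C$ has the form $\sum f_ia_i$ with $f_i\in V$ and $a_i\in\End(P)$. Hence $\Hom(P,Y^C)=V$.

The subspace $\Hom(P,W_jM)$ is stable under $C$, so
\[
 \Hom(P,Y^C\cap W_jM)=C\Hom(P,Y\cap W_jM).
\]
Project this equality to
\[
 \textstyle\Hom(P,\gr_jM)=\bigoplus_\nu H^\nu_j\otimes\Hom(P,\hL(\nu)),
\]
on which $C$ acts as $C\otimes C$. The image of $\Hom(P,Y\cap W_jM)$ is $\bigoplus_\nu H^\nu_j(Y)\otimes\Hom(P,\hL(\nu))$, and similarly for $Y^C$. Since $\Hom(P,\hL(\nu))\ne0$ whenever $H^\nu_j\ne0$, the first claim follows.

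If $Y=eM$ for an idempotent $e$, then $Y^C=C(e)M$. The group $\C^\times$ acts on $\End(M)$ by algebra automorphisms, with $t$ acting as $t^b$ in bidegree $(a,b)$, and $C$ is the action of $-1$. A connected group fixes each simple factor of $\End(M)/\rad\End(M)$ and preserves ranks there. So $C(e)$ is conjugate to $e$.
\end{proof}

\begin{prop}\label{prop:split}
Let $Y\subset M$ be a submodule with $\deg_MY=0$. Then $Y$ is a direct summand of $M$ in $\cC$. Moreover, $\soc Y\cong\hd Y$.
\end{prop}

\begin{proof}
Include $Y$ among the modules named in \ref{ss:setup}. Fix $\nu$, and put $Z=\bigoplus_jH^\nu_j(Y)$. By \ref{ss:W}, the maps $N^j\colon H^\nu_j(Y)\to H^\nu_{-j}(Y)$ are bijective. So, with $Z_j=Z\cap P^\nu_j$, we have Lefschetz decompositions
\[
 \textstyle Z=\bigoplus_{0\le i\le j}N^iZ_j,\qquad CZ=\bigoplus_{0\le i\le j}N^iCZ_j .
\]
As $N$ is skew, $N^iZ_j$ is orthogonal to $N^{i'}CZ_{j'}$ unless $j=j'=i+i'$. In that case the pairing is $\pm\langle x,N^jCy\rangle$ for $x,y\in Z_j$, which is non-degenerate by Proposition \ref{prop:HR}(c). Therefore $Z$ and $CZ$ are perfectly paired, and
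\begin{equation}\label{eq:compl}
 \textstyle Z\oplus(CZ)^\perp=\bigoplus_jH^\nu_j .
\end{equation}

Put $\cY=Y^\alpha$ and $\cY'=(Y^C)^\alpha$. Let $\mathcal K\subset\cM$ be the orthogonal of $\cY'$, that is, the kernel of $\cM\cong\cM^\vee\to\cY'^\vee$. Give all three subsheaves the filtration induced by $\cW_\bullet$. Since $\cW_j^\perp=\cW_{-j-1}$, the subobject $\gr\mathcal K$ of $\gr\cM$ is the orthogonal of $\gr\cY'$. By Lemma \ref{lem:twist}, its $\cL_\nu$-multiplicity space is $(CZ)^\perp$.

Now \eqref{eq:compl} gives $\gr\cY\oplus\gr\mathcal K=\gr\cM$. Hence $\cY\oplus\mathcal K=\cM$. By (F2), the projection $\cM\to\cY$ comes from a map $M\to Y$ which is the identity on $Y$.

Thus $Y$ is a summand, and so $\cY'\cong\cY$ by Lemma \ref{lem:twist}. It follows that
\[
 \cY\cong\cM/\mathcal K\cong\cY'^\vee\cong\cY^\vee .
\]
As $\cL_\nu^\vee\cong\cL_\nu$, property (F2) gives $\dim\Hom(\hL(\nu),Y)=\dim\Hom(Y,\hL(\nu))$ for every composition factor $\hL(\nu)$ of $M$.
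\end{proof}

\begin{prop}\label{prop:rad}
The radical of $\End_\cC(M)$ consists of the endomorphisms that induce zero on every $\gr_jM$.
\end{prop}

\begin{proof}
These endomorphisms form a nilpotent ideal $I$. Every endomorphism commutes with $N$, so $\End_\cC(M)/I$ acts faithfully on $\bigoplus_{\nu,j}P^\nu_j$. Give this space the inner product of Proposition \ref{prop:HR}(c).

For an endomorphism $f$, let $f^\dagger$ be its adjoint under $\cM\cong\cM^\vee$. By (F2), both $f^\dagger$ and $C(f^\dagger)$ lie in $\End_\cC(M)$. For $x,y\in P^\nu_j$ we have
\[
 \langle fx,N^jCy\rangle=\langle x,N^jf^\dagger Cy\rangle=\langle x,N^jC\,(C(f^\dagger)y)\rangle .
\]
So $\End_\cC(M)/I$ is an algebra of operators on a finite dimensional Hilbert space which is closed under adjoints. Such an algebra is semisimple.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
We may work in one coset of $X/Q$ at a time. Then $M$ is a direct summand of a $U$-module $M'$ whose restriction to $\cC$ is a product sum.

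In (a), clearly (i) implies (ii), and (ii) implies (iii) by \ref{ss:W}. Assume (iii). Then $\deg_{M'}Y=\deg_MY=0$. By Proposition \ref{prop:split} and Lemma \ref{lem:small}(b), $Y$ is a $U$-summand of $M'$, and hence of $M$.

The first statement of (b) holds for $M'$ by Proposition \ref{prop:rad} and Lemma \ref{lem:small}(c), and it passes to summands. Apply it to $Y\oplus M$, where $Y\in\F$, and consider a map $f\colon Y\to M$.

If $f$ is not a split injection, then it lies in the radical, so it sends $Y=W_{d(Y)}Y$ into $W_{d(Y)-1}M$. If $f$ is a split injection, it does not do so, because $\gr_{d(Y)}Y\ne0$. The maps that are not split injections form a subspace whose codimension is the multiplicity of $Y$ in $M$. This gives the formula. \qed

\section{Loewy structure and rigidity}\label{sec:loewy}\noindent
To compare $W_\bullet$ with the radical series, we must show that extensions occur only between adjacent layers. This comes from a bound on weights.

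\begin{lem}\label{lem:ext}
The group $\Ext^1(\cL_\nu,\cL_{\nu'})$ has weights $\le1$ if $\nu\ne\nu'$, and weights $\le2$ if $\nu=\nu'$.
\end{lem}

\begin{proof}
Let $i$ be the inclusion of a closed subvariety containing neither $S_\nu$ nor $S_{\nu'}$. Then $i^*\cL_\nu$ lies in perverse degrees $\le-1$, and $i^!\cL_{\nu'}$ lies in perverse degrees $\ge1$. So restriction to the complement of this subvariety is injective on $\Ext^1$.

If neither support contains the other, we remove their intersection and find that $\Ext^1=0$. If $\nu=\nu'$, we get an embedding in $H^1(S_\nu^\circ,\C)$, which has weights $\le2$.

By duality, it remains to treat the case $\nu'<\nu$. Let $n=\dim S_{\nu'}$, and remove $S_{\nu'}\setminus S_{\nu'}^\circ$. The cohomology sheaves of $\cL_\nu$ on $S^\circ_{\nu'}$ are locally constant and lie in degrees $<-n$. Hence, for $x\in S^\circ_{\nu'}$, our group embeds in
\[
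 \Hom\bigl(\mathcal H^{-n-1}_x\cL_\nu,\ \mathcal H^{-n}_x\cL_{\nu'}\bigr).
\]
The second stalk has weight $-n$. It suffices to show that the first is pure of weight $-n-1$.

Addition of divisors identifies $S_\nu$ near $x$, \'etale locally and compatibly with open strata, with $\A^{\nu-\nu'}\times S^\circ_{\nu'}$. Up to a shift and a constant Hodge structure, $\cL_\nu$ is there the pull-back of an intermediate extension $\mathcal N$ of a rank one local system of finite order on the open stratum of $\A^{\nu-\nu'}$. Scaling contracts $\A^{\nu-\nu'}$ to the origin, and $\mathcal N$ is equivariant for a finite cover of $\C^\times$. So the stalk of $\mathcal N$ at the origin equals its global cohomology. Taking stalks does not raise weights, and taking global cohomology does not lower them. Hence the stalk is pure.
\end{proof}

\begin{prop}\label{prop:strict}
For $M\in\add\F$ and every $j$ we have $W_{j-1}M\cap\rad M=\rad W_jM$.
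\end{prop}

\begin{proof}
The statement passes to direct summands. By Lemma \ref{lem:small}(a), we may therefore work in $\cC$ with a product sum $M$. The right side lies in the left, since $\gr_jM$ is semisimple.

Conversely, let $f\colon W_jM\to\hL(\nu)$ be a map to a simple module. We must show that $f$ vanishes on $W_{j-1}M\cap\rad M$. Consider the exact sequence of mixed Hodge structures
\[
 \Hom(\cM,\cL_\nu)\longrightarrow\Hom(\cW_j,\cL_\nu)\stackrel{\delta}{\longrightarrow}\Ext^1(\cM/\cW_j,\cL_\nu).
\]

We claim that the image of $\delta$ has weights $\le-j$. Restrict classes to the subobject $\gr_{j+1}\cM$ of $\cM/\cW_j$. The kernel of this restriction is a quotient of $\Ext^1(\cM/\cW_{j+1},\cL_\nu)$, which has weights $\le2-(j+2)=-j$ by Lemma \ref{lem:ext}. By (F2), a class in the image of $\delta$ comes from an extension in $\cC$. As $\hL(\nu)$ has no self-extensions, the class vanishes on the $\cL_\nu$-isotypic part of $\gr_{j+1}\cM$. On the other isotypic parts, Lemma \ref{lem:ext} gives weights $\le1-(j+1)=-j$. This proves the claim.

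Morphisms of mixed Hodge structures are strict, so $\delta f=\delta f_0$ for some $f_0$ of weight $\le-j$. Since $\Hom(\cW_{j-1},\cL_\nu)$ has weights $\ge1-j$, the map $f_0$ vanishes on $W_{j-1}M$. The difference $f-f_0$ extends to $M$, so it vanishes on $W_jM\cap\rad M$. Hence $f$ vanishes on $W_{j-1}M\cap\rad M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Part (a) follows from Proposition \ref{prop:HR}(a) and Lemma \ref{lem:small}(a). It shows that the Loewy length is at most $2d+1$.

For the reverse inequality, let $Z$ be a module of Loewy length at most two with simple head $L$. Then $NZ$ is a quotient of $Z$ lying in $\rad Z$, so it is zero or isomorphic to $L$. As $L$ has no self-extensions, $NZ=0$. Every module of Loewy length at most two is a sum of such submodules $Z$, so $N$ vanishes on it. Hence $N\rad^iM\subset\rad^{i+2}M$ for all $i$. Since $N^dM\ne0$, we get $\rad^{2d}M\ne0$. This proves (b).

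By Proposition \ref{prop:split} and Lemma \ref{lem:small}(a), the semisimple $U$-modules $\soc M$ and $\hd M$ have the same character. This proves (c).

For (d), a filtration with semisimple layers and of minimal length lies between the radical and socle series. So if $M$ is rigid, both series equal $W_\bullet M$, and $\soc M=W_{-d}M=N^dM$.

Conversely, suppose that $\soc M=N^dM$. By (c), the head of $M$ has the same length as $\gr_{-d}M\cong\gr_dM$, so $\rad M=W_{d-1}M$. Proposition \ref{prop:strict} then gives $\rad W_jM=W_{j-1}M$ for all $j\le d$. Thus $W_\bullet M$ is the radical series. The dual $M^*$ also lies in $\add\F$, and $\rad M^*=(\soc M)^\perp=W_{d-1}M^*$. The same argument shows that $W_\bullet M^*$ is the radical series of $M^*$, so $W_\bullet M$ is the socle series of $M$.

Finally, $N^dM$ is a non-zero semisimple submodule, so it equals $\soc M$ whenever the socle is simple. \qed

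\section{Reduction modulo $p$}\label{sec:modp}\noindent
In this section $\ell=p$ is prime.

\subsection{Proof of Theorem \ref{thm:C}}
By \cite{AJS}, for large $p$ we have $\ch\overline L(\nu)=\ch L(\nu)$ for all restricted $\nu$. For $\SL_3$ this is classical, and holds for all $p\ge5$.

Let $\nu=\nu_0+p\nu_1\le2(p-1)\rho$ be dominant, with $\nu_0$ restricted, and let $\alpha_0^\vee$ be the highest coroot. Then $\langle\nu_1+\rho,\alpha_0^\vee\rangle\le3h-4$. So for $p\ge3h-4$, the character of $\overline L(\nu_1)$ is given by Weyl's formula. The tensor product theorems of Steinberg and Lusztig now give \eqref{eq:L} for restricted $\lambda,\mu$.

Assume \eqref{eq:L}. The modules $L(\nu)$ and the operator $\theta$ are defined over $\mathbb Q(\zeta)$, and hence so is the filtration $W_\bullet M$. Its layers are semisimple over $\mathbb Q(\zeta)$. Let $\cO=\mathbb Z[\zeta]_{(1-\zeta)}$, a discrete valuation ring with residue field $\mathbb F_p$, and let $U_\cO$ be Lusztig's $\cO$-form. A $U_\cO$-lattice gives a $G$-module on tensoring with $k$, compatibly with tensor products \cite[II.H]{Ja}.

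For each $\nu$ occurring in \eqref{eq:L}, let $L_\cO(\nu)$ be the lattice generated by a highest weight vector. By \eqref{eq:L} it reduces to $\overline L(\nu)$. These reductions are simple and pairwise non-isomorphic, so the map
\[
 \textstyle U_\cO\longrightarrow\Lambda=\prod_\nu\End_\cO(L_\cO(\nu))
\]
is surjective after reduction. By Nakayama's lemma it is surjective. Every $\Lambda$-lattice is a direct sum of lattices $L_\cO(\nu)$. Consequently, any $U_\cO$-lattice in a direct sum of these $L(\nu)$ has semisimple reduction.

Now filter $L_\cO(\lambda)\otimes L_\cO(\mu)$ by its intersections with the $W_jM$. The successive quotients are lattices in the modules $\gr_jM$. They are free over $\cO$, so reduction gives a filtration of $\overline M$. By the previous paragraph its layers are semisimple, with the stated multiplicities. The remaining assertions follow from \ref{ss:W}, since $N\colon\gr_{j+2}M\to\gr_jM$ is injective for $j\ge0$. \qed

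\begin{eg}
Take $G=\SL_3$ and $p=5$. By \cite{BDM2}, one block component of $\overline L(3,1)\otimes\overline L(3,1)$ is $M(1,3)\oplus\overline L(0,2)$, where $M(1,3)$ is the summand that is neither simple nor tilting. It is rigid, with head and socle $\overline L(1,3)$ and middle layer $\overline L(7,0)\oplus\overline L(0,2)\oplus\overline L(0,5)$.

No composition factor occurs three times in this component, so the filtration of Theorem \ref{thm:C} induces at most three layers on it. On $M(1,3)$ these must be the Loewy layers. By symmetry, the summand $\overline L(0,2)$ lies in the middle layer. So the corresponding component of the quantum tensor product has
\[
 \gr_{\pm1}=L(1,3),\qquad \gr_0=L(7,0)\oplus L(0,2)^{\oplus2}\oplus L(0,5).
\]
On that component $N^2=0$, and the image of $N$ is $L(1,3)$. By Theorem \ref{thm:A}, every simple submodule other than this image is a direct summand.
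\end{eg}

\end{document}
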